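\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{arXiv:#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\begin{document}

\title[Soliton Resolution for the Toda Lattice]{Soliton Resolution in the Energy Norm for the Toda Lattice}
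\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long-time behavior of all finite-energy solutions of the Toda lattice. Up to an error which
tends to zero in the energy norm, every such solution is a sum of solitons, possibly infinitely many, and a linear
wave with an explicit amplitude and a slowly varying phase correction. No smallness, moment, or spectral assumptions
are made. Inverse scattering is not available for these data. Its place is taken by a Liouville theorem for rescaled
transfer matrices, combined with a sum rule.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Toda lattice
\[
\ddot q_n=\E^{q_{n-1}-q_n}-\E^{q_n-q_{n+1}},\quad n\in\Z,\quad t\in\R,
\]
the integrable nonlinear version of the discrete wave equation $\ddot q_n=q_{n+1}-2q_n+q_{n-1}$.
We collect velocities and relative displacements in one real sequence, $u_{2n}=-\dot q_n$ and
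$u_{2n+1}=q_n-q_{n+1}$, so that
\begin{equation}\label{toda}
\dot u_{2n}=\E^{u_{2n+1}}-\E^{u_{2n-1}},\qquad \dot u_{2n+1}=u_{2n+2}-u_{2n}.
\end{equation}
The conserved energy is
\[
\cE(u)=\sum_{m\in\Z}V_m(u_m),\qquad
V_m(x)=\begin{cases} x^2/2,& m\text{ even},\\ \E^x-1-x,& m\text{ odd}.\end{cases}
\]
It is finite precisely for $u\in\ell^2=\ell^2(\Z)$, and on each of its sublevel sets $V_m(u_m)$ is comparable
to $u_m^2$. Hence every $u(0)\in\ell^2$ gives rise to a unique global solution, which is bounded in $\ell^2$.

The asymptotics of this solution will be expressed through the Jacobi operator
\begin{equation}\label{H}
(H\psi)_n=a_n\psi_{n+1}+a_{n-1}\psi_{n-1}+b_n\psi_n,\qquad a_n=\E^{u_{2n+1}/2},\quad b_n=u_{2n},
\end{equation}
taken at $t=0$. Outside its essential spectrum $[-2,2]$ it has $N\le\infty$ simple eigenvalues
$\lambda_j=2\epsilon_j\cosh\kappa_j$, $j\ge1$, where $\epsilon_j=\pm1$ and $\kappa_j>0$. To $\lambda_j$ belongs the
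profile $Q^j(x)\in\ell^2$, centered at $x\in\R$,
\begin{equation}\label{Q}
Q^j_m(x)=\begin{cases}
\dfrac{2\epsilon_j\sinh^2\kappa_j}{\cosh\kappa_j+\cosh(\kappa_j(m-2x))},& m\text{ even},\\[3mm]
\log\Big(1+\dfrac{2\sinh^2\kappa_j}{1+\cosh(\kappa_j(m-2x))}\Big),& m\text{ odd}.
\end{cases}
\end{equation}
The soliton $Q^j(x+v_jt)$, with $v_j=-\epsilon_j\kappa_j^{-1}\sinh\kappa_j$, solves \eqref{toda}.
To the continuous spectrum belongs the function
\begin{equation}\label{nu}
\nu(\theta)=-\frac1\pi\log|T(\theta)|,\qquad
|T(\theta)|^2:=\frac{|W(\psi^+,\overline{\psi^+})\,W(\psi^-,\overline{\psi^-})|}{|W(\psi^+,\psi^-)|^2},
\qquad 0<\theta<\pi.
\end{equation}
Here $\psi^\pm$ are the boundary values at $2\cos\theta$ of the Weyl solutions of $H$, and
$W(\psi,\phi)=a_n(\psi_n\phi_{n+1}-\psi_{n+1}\phi_n)$. For rapidly decaying data $|T|$ is the modulus of the
transmission coefficient; see \cite{R} for the general notion. For $u(0)\in\ell^2$ one has $0\le\nu<\infty$
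almost everywhere.

Our main result (Theorem~\ref{thm:main}) says that for \emph{every} $u(0)\in\ell^2$
\begin{equation}\label{main}
\Big\|u(t)-\sum_{j\le N(t)}Q^j(x_j(t))-w(t)\Big\|_{\ell^2}\to0,\quad t\to\infty,
\end{equation}
where $N(t)$ is finite and tends to $N$, the centers satisfy $x_j(t)=v_jt+o(t^{1/2})$, and the radiation is
\begin{equation}\label{rad}
w_m(t)=\sqrt{\frac8\pi}\int_0^\pi\sqrt{\nu(\theta)}\,\sin\theta\,
\cos\big(m\theta+2t\sin\theta+\alpha(\theta,t)\big)\,d\theta .
\end{equation}
The real function $\alpha$ is a \emph{slow phase}, by which we mean that it is smooth in $\theta\in[0,\pi]$ and
\begin{equation}\label{slow}
\sup_\theta|\partial_\theta\alpha(\theta,t)|=o(t^{1/2}),\qquad
\sup_\theta|\partial^2_\theta\alpha(\theta,t)|=o(t).
\end{equation}
Without $\alpha$, the sequence \eqref{rad} solves the discrete wave equation in the form
$\dot w_m=w_{m+1}-w_{m-1}$. A slow phase affects neither the modulus of the Fourier transform of this wave nor its
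asymptotic envelope and local wave number (Proposition~\ref{prop:free}). Thus \eqref{main} proves the soliton
resolution conjecture for the Toda lattice on the whole energy space, with convergence in the energy norm. We obtain
no rate of convergence and no formula for $\alpha$.

For the linear discrete wave and Schr\"odinger equations with a potential, Egorova, Kopylova, and Teschl \cite{EKT}
derived dispersion estimates from the fact that a finite first moment places the scattering matrix in the Wiener
algebra. They point to the stability of solitons in nonlinear lattices as an application of such estimates.
The nonlinear theory has relied on moment conditions as well. Long-time asymptotics of Zakharov--Manakov type
\cite{ZM} were found for the Toda lattice by Novokshenov and Habibullin \cite{NH}. They were proved with the method of
Deift and Zhou \cite{DZ} by Kamvissis \cite{Ka} in the absence of solitons, and by Kr\"uger and Teschl \cite{KT} in
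general. The theorems of \cite{KT} are pointwise and have error bounds. They assume a finite second moment in the
soliton region and a finite sixth moment in the similarity region, and they leave out the zones $|n|\approx t$. The
phase found there contains the term $\nu(\theta)\log t$, so $\alpha$ cannot be dropped from \eqref{rad}.
In the energy space, Mizumachi \cite{M} proved asymptotic stability of a single soliton. Exponentially weighted
perturbations of one or several solitons are treated in \cite{MP,BHW}. Among recent works on other equations we mention
soliton resolution for the Benjamin--Ono equation by Gassot, G\'erard, and Miller \cite{GGM} (see also \cite{PT} for
data in $H^s\cap L^1$), and the study \cite{Ch} of generalized modified scattering for the defocusing cubic
Schr\"odinger equation.

The passage from moment conditions to $\ell^2$ changes the spectral problem completely. Jost solutions need not exist,
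$N$ can be infinite, $\nu$ is merely measurable, and eigenvalues as well as singular continuous spectrum can be embedded
in $[-2,2]$; see \cite{KS}. According to \eqref{main}, the embedded singular spectrum produces no coherent structure
and carries no energy. Slow decay of the data does show up in the paths of the solitons. Put
\begin{equation}\label{L0}
L^\pm(x)=\sum_{0<m\le2x}(\pm1)^mu_m(0),
\end{equation}
where for $x<0$ the sum means $-\sum_{2x<m\le0}$. Then $L^\pm(x)=o(|x|^{1/2})$, and we show that
\begin{equation}\label{path}
x_j(t)=v_jt+\frac{(\epsilon_j+\cosh\kappa_j)L^+(v_jt+t)+(\epsilon_j-\cosh\kappa_j)L^-(v_jt-t)}
{4\kappa_j\sinh\kappa_j}+O(t^{1/3}).
\end{equation}

Several consequences are collected in Corollary~\ref{cor}. The first is dispersive decay,
\begin{equation}\label{decay}
\Big\|u(t)-\sum_{j\le N(t)}Q^j(x_j(t))\Big\|_{\ell^p}\to0,\qquad 2<p\le\infty .
\end{equation}
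The second is the distribution of the energy over velocities. With $\cE_j=\sinh2\kappa_j-2\kappa_j$ we have
\begin{equation}\label{distr}
\sum_{m}V_m(u_m(t))\,\chi\Big(\frac m{2t}\Big)\to
\sum_{j\ge1}\cE_j\,\chi(v_j)+4\int_0^\pi\chi(-\cos\theta)\,\nu(\theta)\sin^2\theta\,d\theta
\end{equation}
for all bounded continuous $\chi$. In particular, solitons are the only nonzero finite-energy solutions which stay
localized, so that there are no standing or moving breathers. The hypothesis $u(0)\in\ell^2$ is sharp on the scale of
$\ell^p$ spaces, and so is the exponent $1/2$ in the estimate for $x_j(t)-v_jt$ (Remarks~\ref{rem:lp}
and~\ref{rem:path}).

The proof locates the energy instead of solving an inverse problem. Each eigenvalue forces energy at least $\cE_j$
to travel with velocity $v_j$ (Section~\ref{sec:sol}). The central step is a corresponding lower bound along almost
every ray $n=-t\cos\theta_0$ (Section~\ref{sec:sim}). There we magnify the transfer matrix from $(0,0)$ to $(n,t)$ on
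the scale $|\theta-\theta_0|\sim t^{-1/2}$. A representation of the Weyl solutions by positive measures
(Theorem~\ref{thm:rep}) gives compactness, and Liouville's theorem identifies the limit. The lower bounds add up to
the total energy. Hence all of them are attained, and the case of equality yields \eqref{main}.

Several ingredients come from earlier work. The case $\chi=1$ of \eqref{distr} is a whole-line form of the sum rule
of Killip and Simon \cite{KS}, and Lemmas~\ref{lem:F} and~\ref{lem:sum} adapt their step-by-step method; see also
\cite{DK}. Sum rules were used to characterize solitons variationally in \cite{KV}. The passage from a logarithmic
derivative to parabolic cylinder functions goes back to Its \cite{It}; see also \cite{DZ}. Rescaling transfer matrices
at a point where the Weyl function has a nontangential limit is an idea from the theory of universality limits
\cite{ELS}, where it is used on a different scale.

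Constants denoted by $C$ and $c$ may depend on the solution, but not on $n$ or $t$.

\section{Linear waves}
\label{sec:free}

We first determine the shape of \eqref{rad} in physical space. For a real function $A\in L^2(-1,1)$, extended by zero,
and a slow phase $\alpha$ let
\begin{equation}\label{wA}
w_m[A,\alpha](t)=\re\frac1{\sqrt\pi}\int_0^\pi A(-\cos\theta)\sqrt{\sin\theta}\,
\E^{\I(m\theta+2t\sin\theta+\alpha(\theta,t))}d\theta .
\end{equation}
Parseval's identity gives
\begin{equation}\label{pars}
\|w[A,\alpha](t)\|_{\ell^2}=\|A\|_{L^2}.
\end{equation}
For $|m|<2t$ the stationary point of $m\theta+2t\sin\theta$ and the critical value are
\[
\theta_m=\arccos(-m/2t),\qquad \Phi_m=m\theta_m+2t\sin\theta_m .
\]
For $|m|\ge2t$ we set $\Phi_m=0$.

\begin{proposition}\label{prop:free}
If $A\in C_c^\infty(-1,1)$, then
\[
w_m[A,\alpha](t)-t^{-1/2}A\Big(\frac m{2t}\Big)\cos\Big(\Phi_m+\alpha(\theta_m,t)-\frac\pi4\Big)\to0
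\quad\text{in }\ell^2,\quad t\to\infty .
\]
For every $A\in L^2(-1,1)$ we have $\|w[A,\alpha](t)\|_{\ell^\infty}\to0$.
\end{proposition}

\begin{proof}
Let $\tilde w_m$ be the right-hand side of \eqref{wA} without the real part, and let $A$ be supported in $[-r,r]$, $r<1$.
For $|m|\le2rt$ the substitution $\theta=\theta_m+\zeta t^{-1/2}$ gives
\[
\tilde w_m=t^{-1/2}\E^{\I\Phi_m}\int g(\zeta)\E^{\I\varphi(\zeta)}d\zeta .
\]
The following statements hold uniformly in $m$. By \eqref{slow}, $g$ is bounded and $g',g''\to0$ uniformly.
On the support of $g$ we have $|\varphi'(\zeta)|\ge c|\zeta|$ and $|\varphi''|+|\varphi'''|\le C$. Finally,
$\varphi(\zeta)+\zeta^2\sin\theta_m\to0$ locally uniformly. After two integrations by parts, the smoothly cut off region
$|\zeta|\ge K$ contributes $O(1/K)$. Letting first $t$ and then $K$ tend to infinity we arrive at the Fresnel integral,
whence
\[
\tilde w_m=t^{-1/2}\Big(A\Big(\frac m{2t}\Big)\E^{\I(\Phi_m+\alpha(\theta_m,t)-\pi/4)}+o(1)\Big),\qquad |m|\le2rt .
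\]
These $m$ contribute $2\|A\|^2_{L^2}+o(1)$ to $\|\tilde w\|_{\ell^2}^2=2\|A\|^2_{L^2}$, so the other $m$ are negligible.
This proves the first claim. The second follows from it by \eqref{pars} and density.
\end{proof}

The longest waves of the nonlinear lattice also propagate linearly. For a finite-energy solution of \eqref{toda} set
\[
L_n^\pm(t)=\sum_{0<m\le2n}(\pm1)^mu_m(t)+\int_0^t\big(\E^{u_1(\tau)}-1\pm u_0(\tau)\big)d\tau .
\]
Then
\begin{equation}\label{Lrel}
L^\pm_n-L^\pm_{n-1}=u_{2n}\pm u_{2n-1},\quad \dot L_n^\pm=\E^{u_{2n+1}}-1\pm u_{2n},\quad
|L_n^\pm-L_k^\pm|\le C|n-k|^{1/2}.
\end{equation}

\begin{lemma}\label{lem:L}
Uniformly in $n\in\Z$ and $t\ge1$ we have $L^\pm_n(t)=L^\pm(n\pm t)+O(t^{1/3})$. In particular,
$L_n^\pm(t)=o(t^{1/2})$ for $|n|\le Ct$.
\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\R)$ whose integer translates add up to one, and an integer $l\ge1$. The weights
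$\chi_k=l^{-1}\chi\big((k-n\mp(t-\tau))/l\big)$ satisfy $\sum_k\chi_k=1$. Moreover,
$\pm\partial_\tau\chi_k=\chi_{k+1}-\chi_k+r_k$, where $r_k=O(l^{-3})$ is supported on an interval of length $O(l)$ and
$\sum_kr_k=0$. By \eqref{Lrel} and summation by parts,
\[
\frac d{d\tau}\sum_k\chi_kL_k^\pm(\tau)
=\sum_k\chi_k\big(u_{2k+1}-u_{2k-1}+V_{2k+1}(u_{2k+1})\big)+O(l^{-3/2})=O(l^{-1}).
\]
At $\tau=t$ and $\tau=0$ the weighted sum differs by $O(l^{1/2})$ from $L_n^\pm(t)$ and $L^\pm(n\pm t)$, respectively.
Now choose $l=\floor{t^{2/3}}$.
\end{proof}

\section{Weyl solutions and the transfer matrix}
\label{sec:weyl}

The facts about Jacobi operators recalled in this section can be found in \cite[Ch.~2 and 12]{tjac}. We write
\[
z=\E^{\I\theta},\qquad\lambda=z+z^{-1}=2\cos\theta,\qquad s=z-z^{-1}=2\I\sin\theta .
\]
The half-disc $\D_+=\{|z|<1,\ \im z>0\}$ corresponds to $0<\re\theta<\pi$, $\im\theta>0$, and also to $\im\lambda<0$.
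On it $\im s>0$. The Pauli matrices are $\sigma_3=\diag(1,-1)$ and
$\sigma_1=\big(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\big)$. We also need the weights
\[
c_m=1\quad(m\text{ even}),\qquad c_m=\cos\theta\quad(m\text{ odd}).
\]

To a solution of $H\psi=\lambda\psi$ we assign vectors $X_n\in\C^2$ by
\[
\begin{pmatrix}\psi_n\\a_n\psi_{n+1}\end{pmatrix}=\begin{pmatrix}1&1\\z&z^{-1}\end{pmatrix}X_n .
\]
In one step the vector on the left is multiplied by
$\big(\begin{smallmatrix}1&0\\-b_{n+1}&1\end{smallmatrix}\big)
\big(\begin{smallmatrix}0&1\\-1&\lambda\end{smallmatrix}\big)\diag(a_n,a_n^{-1})$. Conjugating the three factors we get
\begin{equation}\label{step}
X_{n+1}=\E^{u_{2n+2}K_0}\,z^{\sigma_3}\,\E^{u_{2n+1}K_1}X_n,
\end{equation}
where
\[
K_0=\frac1s\begin{pmatrix}-1&-1\\1&1\end{pmatrix},\qquad
K_1=\frac1s\begin{pmatrix}-\cos\theta&-z^{-1}\\z&\cos\theta\end{pmatrix}.
\]

Let $u(t)$ solve \eqref{toda}. Every solution of $H(0)\psi=\lambda\psi$ extends uniquely to a solution of the Lax pair
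\begin{equation}\label{lax}
H(t)\psi=\lambda\psi,\qquad\dot\psi_n=\tfrac12(a_n\psi_{n+1}-a_{n-1}\psi_{n-1}),
\end{equation}
and square summability near $+\infty$ or $-\infty$ is preserved \cite[Sect.~12.4]{tjac}. At fixed $n$,
\begin{equation}\label{time}
\frac d{dt}\begin{pmatrix}\psi_n\\a_n\psi_{n+1}\end{pmatrix}
=\begin{pmatrix}(b_n-\lambda)/2&1\\-a_n^2&(\lambda-b_n)/2\end{pmatrix}
\begin{pmatrix}\psi_n\\a_n\psi_{n+1}\end{pmatrix},
\end{equation}
which for $u=0$ means $\dot X_n=\I\sin\theta\,\sigma_3X_n$. The transfer matrix is defined by
$X_n(t)=\cT_n(t,\theta)X_0(0)$. By \eqref{step} and \eqref{time} it is holomorphic in $z\ne0,\pm1$ and satisfies
\begin{equation}\label{sym}
\det\cT_n=1,\qquad\cT_n(t,\bar\theta)=\sigma_1\overline{\cT_n(t,\theta)}\sigma_1 .
\end{equation}
In particular, for real $\theta$ it preserves the form $|X^1|^2-|X^2|^2$.

For $z\in\D_+$ let $\psi^\pm$ be the solutions which are square summable near $\pm\infty$. In terms of the restrictions
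of $H$ to half-lines, the ratios $M_n^\pm=a_n\psi^\pm_{n+1}/\psi^\pm_n$ are
\begin{equation}\label{M}
\begin{aligned}
M_n^+&=a_n^2\langle\delta_{n+1},(\lambda-H_{>n})^{-1}\delta_{n+1}\rangle,\\
M_n^-&=\lambda-b_n-a_{n-1}^2\langle\delta_{n-1},(\lambda-H_{<n})^{-1}\delta_{n-1}\rangle .
\end{aligned}
\end{equation}
Hence $\pm\im M_n^\pm>0$. The corresponding vectors have the form
\[
X_n^+=\xi_n^+\begin{pmatrix}1\\f_n^+\end{pmatrix},\qquad X_n^-=\xi_n^-\begin{pmatrix}f_n^-\\1\end{pmatrix},\qquad
f_n^\pm=\frac{z^{\pm1}-M_n^\pm}{M_n^\pm-z^{\mp1}},
\]
with $\xi_n^\pm\ne0$. The number $M_n^\pm$ is closer to $z^{\pm1}$ than to its conjugate, and
$|M_n^\pm-z^{\mp1}|\ge\im z$. Therefore
\begin{equation}\label{fbound}
|f_n^\pm|\le1+\frac{|z^{-1}-\bar z|}{\im z}.
\end{equation}
Furthermore,
\begin{equation}\label{prod}
\frac{\xi^\pm_{n+1}}{\xi^\pm_n}=\frac{M_n^\pm}{a_n}\,\frac{M_{n+1}^\pm-z^{\mp1}}{M_n^\pm-z^{\mp1}},\qquad
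1-f_n^+f_n^-=\frac{s\,(M_n^+-M_n^-)}{(M_n^+-z^{-1})(z-M_n^-)} .
\end{equation}
Every factor in \eqref{prod} maps $\D_+$ into a half-plane, so both expressions have logarithms with bounded imaginary
part. The determinant $\det(X_n^+,X_n^-)=\xi_n^+\xi_n^-(1-f_n^+f_n^-)$ depends on neither $n$ nor $t$.

We will use the following part of \cite[Theorem~1]{KS}: if a half-line Jacobi matrix is a Hilbert--Schmidt perturbation
of the free one, then the absolutely continuous part of its spectral measure has a positive density almost everywhere on
$[-2,2]$. Consequently, for $u\in\ell^2$ and almost every $\theta\in(0,\pi)$, the functions $M_0^\pm$ have nonreal
nontangential limits. At these points $|f_0^\pm|<1$, and \eqref{nu} becomes
\begin{equation}\label{T}
\E^{-2\pi\nu}=\frac{4\,|\im M_0^+\im M_0^-|}{|M_0^+-M_0^-|^2}
=\frac{(1-|f_0^+|^2)(1-|f_0^-|^2)}{|1-f_0^+f_0^-|^2}.
\end{equation}
Thus $0\le\nu<\infty$, with $\nu=0$ if and only if $M_0^+=\overline{M_0^-}$.

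\section{Properties of the transmission coefficient}
\label{sec:trans}

For $u\in\ell^2$ the transmission coefficient itself need not exist, but a renormalized logarithm of it does.
By the transform of a finite measure $\rho\ge0$ we mean $F=\int(\lambda-x)^{-1}d\rho(x)$. On $\D_+$ it satisfies
\begin{equation}\label{Fb}
\im F\ge0,\qquad|F|\le\frac{\rho(\R)}{|\im\lambda|},\qquad|F|^2\le\rho(\R)\frac{\im F}{|\im\lambda|}.
\end{equation}

\begin{lemma}\label{lem:F}
Let $u\in\ell^2$. There are compactly supported measures $\rho,\rho_n^\pm\ge0$ with
\[
\rho(\R)=\cE(u),\qquad\rho_n^+(\R)=\sum_{m>2n}V_m(u_m),\qquad\rho_n^-(\R)=\sum_{m\le2n}V_m(u_m),
\]
and $\rho(\R\setminus[-2,2])=\sum_{j\ge1}\cE_j$, whose transforms $F$, $F_n^\pm$ satisfy on $\D_+$
\begin{align}\label{ratio}
\frac{\xi_n^\pm}{\xi_k^\pm}&=z^{\pm(n-k)}\exp\Big(\frac1s\Big(F_n^\pm-F_k^\pm\mp\sum_{2k<m\le2n}c_mu_m\Big)\Big),
\quad k\le n,\\ \label{glue}
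1-f_n^+f_n^-&=\exp\Big(\frac1s\big(F-F_n^+-F_n^-\big)\Big).
\end{align}
\end{lemma}

\begin{proof}
{\it Step i)} Suppose that $u$ has finite support. Normalize $\psi_n^\pm=z^{\pm n}$ near $\pm\infty$. Then
$T_u=1/\det(X^+,X^-)$ is the transmission coefficient. It is known \cite[Ch.~10]{tjac} that
\[
\frac1{T_u}=\frac{\det\big((H-\lambda)(H_0-\lambda)^{-1}\big)}{\prod_na_n},
\]
where $H_0$ corresponds to $u=0$. This is a real rational function of $z$, holomorphic in $|z|<1$ and of modulus at least
one on the unit circle. Its zeros in the disc are simple and correspond to the eigenvalues. Put
\[
F_u=-s\log T_u-\sum_mc_mu_m,
\]
with the branch which is real at $z=0$. As $\lambda\to\infty$ we have $s=-\lambda+2\lambda^{-1}+O(\lambda^{-3})$ and
\[
-\log T_u=-\sum_n\log a_n-\frac{\tr(H-H_0)}\lambda-\frac{\tr(H^2-H_0^2)}{2\lambda^2}+O(\lambda^{-3}).
\]
The two traces are $\sum b_n$ and $\sum(b_n^2+2a_n^2-2)$, and so $F_u=\cE(u)\lambda^{-1}+O(\lambda^{-2})$.

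As a function of $\lambda$, $F_u$ is holomorphic off the convex hull of the spectrum and has at most logarithmic
singularities. By Cauchy's formula it is the transform of $\pi^{-1}\im F_u(x-\I0)\,dx$. For $x=2\cos\theta\in(-2,2)$
this density is $-2\pi^{-1}\sin\theta\log|T_u|\ge0$. For $\pm x>2$ it is $\sqrt{x^2-4}$ times the number of eigenvalues
with $\pm\lambda_j>\pm x$. Hence the measure is positive and has mass $\cE(u)$, and $\lambda_j$ contributes
$\int_2^{|\lambda_j|}\sqrt{x^2-4}\,dx=\cE_j$ to it.

Let $u^+$ and $u^-$ be the restrictions of $u$ to $m>2n$ and $m\le2n$, extended by zero. By \eqref{step}, $X_n^\pm$ depends
only on $u^\pm$. Evaluating the determinant for $u^\pm$ at the site $n$ gives $\xi_n^\pm=z^{\pm n}/T_{u^\pm}$.
Thus $F=F_u$ and $F_n^\pm=F_{u^\pm}$ satisfy \eqref{ratio} and \eqref{glue}.
\smallskip\\
{\it Step ii)} For general $u$ apply Step i) to the restrictions of $u$ to $|m|\le K$. The measures have bounded masses
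and a common compact support. Along a subsequence $K\to\infty$ all of them converge weakly, and the limits have the stated
masses. The operators converge in norm, so the $M_n^\pm$ converge, and \eqref{ratio}, \eqref{glue} persist by
\eqref{prod}. The eigenvalue counting functions converge boundedly and almost everywhere on compact subsets of
$\R\setminus[-2,2]$. This identifies $\rho$ there.
\end{proof}

\begin{lemma}\label{lem:sum}
Let $u\in\ell^2$ and $\cE_0=4\int_0^\pi\nu\sin^2\theta\,d\theta\in[0,\infty]$. Then
\[
\sum_{j\ge1}\cE_j\le\cE(u)\le\cE_0+\sum_{j\ge1}\cE_j .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:F} it remains to show $\rho([-2,2])\le\cE_0$. Let $n\ge1$. Formulas \eqref{prod}, \eqref{ratio}, and
\eqref{glue} show that $F-F_n^+-F_{-n}^-$ is a real polynomial in $\lambda$ plus $sg$, where $g$ has bounded imaginary
part in $\im\lambda<0$. For such $g$ the function $g/(\lambda-\I)$ belongs to the Hardy space $H^2$. By Stieltjes inversion,
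$\rho-\rho_n^+-\rho_{-n}^-$ is absolutely continuous. The masses of $\rho_n^+$ and $\rho^-_{-n}$ tend to zero as
$n\to\infty$, and so $\rho$ is absolutely continuous.

For almost every real $\theta$ the quantity $|\xi_n^\pm|^2(1-|f_n^\pm|^2)$ is independent of $n$ by \eqref{sym}. Hence
$|\xi_n^\pm/\xi_0^\pm|^2\ge1-|f_0^\pm|^2$, which by \eqref{ratio} reads
\[
\im F_0^\pm\le\im F_n^\pm-\sin\theta\,\log(1-|f_0^\pm|^2).
\]
As $n\to\pm\infty$ the term $\im F_n^\pm$ tends to zero in $L^1(dx)$, so it can be omitted. Now \eqref{glue} and \eqref{T}
give $\im F\le2\pi\nu\sin\theta$. Since $d\rho=\pi^{-1}\im F\cdot2\sin\theta\,d\theta$ on $[-2,2]$, the claim follows.
\end{proof}

Now let $u(t)$ be a finite-energy solution and let the Weyl solutions evolve by \eqref{lax}. For each $t$ choose
$F_n^\pm(t)$ as in Lemma~\ref{lem:F}, and set
\begin{equation}\label{Omega}
\Omega_n(t)=\I(n\theta+t\sin\theta)-\frac{(1+\cos\theta)L_n^+(t)+(1-\cos\theta)L_n^-(t)}{2s}.
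\end{equation}

\begin{theorem}\label{thm:rep}
For all $n\in\Z$, $t\ge0$, and $z\in\D_+$,
\begin{equation}\label{rep}
\frac{\xi_n^\pm(t)}{\xi_0^\pm(0)}=\exp\Big(\pm\Omega_n(t)+\frac{F_n^\pm(t)-F_0^\pm(0)}s\Big).
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{ratio} and \eqref{Lrel} the quotient of the two sides does not depend on $n$. It equals one at $t=0$.
Fix $t$ and $z$, and let $n\to\pm\infty$. We have $u_m(\tau)\to0$ as $|m|\to\infty$, uniformly for $\tau\in[0,t]$.
By \eqref{time} the matrix taking $X_n(0)$ to $X_n(t)$ therefore tends to $\E^{\I t\sin\theta\,\sigma_3}$. Together with
\eqref{fbound} this gives $\xi_n^\pm(t)/\xi_n^\pm(0)\to\E^{\pm\I t\sin\theta}$. On the other hand, $F_n^\pm(t)$ and
$F_n^\pm(0)$ tend to zero, and $\Omega_n(t)-\Omega_n(0)\to\I t\sin\theta$ by \eqref{Lrel}. So the quotient has the same
value at time $t$ as at time $0$.
\end{proof}

The bounds provided by \eqref{rep} deteriorate near the real axis. They are repaired by a simple case of Levinson's
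$\log\log$ theorem \cite{L}.

\begin{lemma}\label{lem:lev}
Let $g$ be holomorphic near the disc $|\zeta|\le r$ and satisfy $|g(\zeta)|\le\exp(K/|\im\zeta|)$ on it. Then
$|g(\zeta)|\le\exp(6K/r)$ for $|\zeta|\le r/2$.
\end{lemma}

\begin{proof}
Consider the square with vertices $\pm r$, $\pm\I r$, and let $h=(r-\zeta)^{-1}+(r+\zeta)^{-1}$. We have $\re h\ge0$ in the
square and $\re h\ge(2|\im\zeta|)^{-1}$ on its sides. By the maximum principle $|g\,\E^{-2Kh}|\le1$ in the square.
Finally, $|h|\le3/r$ for $|\zeta|\le r/2$.
\end{proof}

\section{The soliton region}
\label{sec:sol}

We begin by following the eigenfunctions. Let $y_j(t)$ denote the right-hand side of \eqref{path} without the error term.
Thus $y_j(t)=v_jt+o(t^{1/2})$.

\begin{lemma}\label{lem:ef}
For every $j$ there are integers $n_j(t)=y_j(t)+O(t^{1/3})$ such that $H(t)$ has a normalized eigenfunction $\phi(t)$
with eigenvalue $\lambda_j$ and
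\[
|\phi_n(t)|\le C_j\,\E^{-\kappa_j|n-n_j(t)|/2},\qquad n\in\Z,\quad t\ge0.
\]
\end{lemma}

\begin{proof}
Let $\phi(t)$ be the solution of \eqref{lax} which starts from a real normalized eigenfunction, and let
$z_j=\epsilon_j\E^{-\kappa_j}$. The functions $M_0^\pm(0)$ are meromorphic near $z_j$. Hence we can normalize $X_0^\pm(0)$
to be holomorphic on a small disc around $z_j$, real for real $z$, and nonzero at $z_j$. At $z_j$ both $\psi^+$ and
$\psi^-$ are nonzero multiples of $\phi$.

The functions $\E^{\mp\Omega_n(t)}X_n^\pm(t)$ are holomorphic on this disc and real for real $z$. By \eqref{rep},
\eqref{Fb}, and \eqref{fbound} they are bounded by $\exp(C/|\im z|)$. Lemma~\ref{lem:lev} bounds them at $z_j$, uniformly
in $n$ and $t$. Using both signs we get $|\phi_n(t)|\le C\E^{-|\gamma_n(t)|}$, where $\gamma_n(t)$ is the value of
$\re\Omega_n(t)$ at $z_j$, that is,
\[
\gamma_n(t)=-\kappa_j(n-v_jt)
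+\frac{(\epsilon_j+\cosh\kappa_j)L_n^+(t)+(\epsilon_j-\cosh\kappa_j)L_n^-(t)}{4\sinh\kappa_j}.
\]
By \eqref{Lrel}, $|\gamma_n-\gamma_k+\kappa_j(n-k)|\le C|n-k|^{1/2}$. So $\gamma_n(t)$ changes sign at some $n=n_j(t)$, and
\[
|\gamma_n(t)|\ge\tfrac12\kappa_j|n-n_j(t)|-C .
\]
This gives the exponential bound. Lemma~\ref{lem:L} and \eqref{Lrel} show that $\gamma_n(t)=O(t^{1/3})$ at
$n=\floor{y_j(t)}$, which locates $n_j(t)$. Finally, $\|\phi(t)\|_{\ell^2}=1$, because
$\partial_t\phi_n^2=a_n\phi_n\phi_{n+1}-a_{n-1}\phi_{n-1}\phi_n$.
\end{proof}

The next lemma belongs to the standard theory of reflectionless operators \cite[Ch.~8]{tjac}. We include the argument
since no decay beyond $\ell^2$ is available.

\begin{lemma}\label{lem:one}
Let $u\in\ell^2$. If $\nu=0$ almost everywhere and $N=1$, then $u=Q^1(x)$ for some $x\in\R$.
\end{lemma}

\begin{proof}
After changing the sign of $b$ and shifting, we may assume that $\lambda_1>2$ and that the eigenfunction does not vanish
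at $0$. The function $G=\langle\delta_0,(\lambda-H)^{-1}\delta_0\rangle=(M_0^--M_0^+)^{-1}$ has purely imaginary boundary
values almost everywhere on $(-2,2)$. It is negative on $(-\infty,-2)$, decreasing on $(2,\lambda_1)$, and positive on
$(\lambda_1,\infty)$. The bounded harmonic function $\arg G$ is determined by its boundary values, and
$G=\lambda^{-1}+b_0\lambda^{-2}+O(\lambda^{-3})$. Therefore
\[
G=\frac{\lambda-\lambda_*}{(\lambda-\lambda_1)\sqrt{\lambda^2-4}},\qquad
\lambda_*=\lambda_1-b_0\in[2,\lambda_1).
\]
By \eqref{M}, $M_0^+$ and $\lambda-b_0-M_0^-$ are the transforms of two measures $\mu^\pm$, and these together with $b_0$
determine $H$. The formula for $G$ shows that $\mu^++\mu^-$ is determined by $b_0$. It is absolutely continuous, except
for an atom at $\lambda_*$ if $\lambda_*>2$. The absolutely continuous parts of $\mu^+$ and $\mu^-$ agree, since
$M_0^+=\overline{M_0^-}$. The atom cannot be shared, for then the two half-line eigenfunctions would combine to an
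eigenfunction of $H$ with eigenvalue $\lambda_*$.

Hence at most two sequences $u$ are possible for each $b_0\in(0,\lambda_1-2)$, and at most one for $b_0=\lambda_1-2$.
The classical profiles $Q^1(x)$ are pairwise distinct and reflectionless, and $\lambda_1$ is their only eigenvalue.
The even function $Q^1_0(x)$ decreases from $\lambda_1-2$ to $0$ on $[0,\infty)$. So these profiles exhaust all
possibilities.
\end{proof}

\section{The similarity region}
\label{sec:sim}

From now on $A$ denotes the amplitude
\begin{equation}\label{A}
A(-\cos\theta)=\sqrt{8\nu(\theta)\sin\theta},
\end{equation}
so that $\frac12\int_{-1}^1A^2dv=\cE_0$ and \eqref{rad} is $w[A,\alpha]$. For $R\ge1$ and $v\in\R$ consider the window
\[
J_R(v,t)=\{m\in\Z:\ -R\sqrt t\le m/2-vt<R\sqrt t\}.
\]
We measure the energy in this window, and the distance from a wave train of amplitude $A(v)$, by
\begin{align*}
E_R(v,t)&=\frac{\sqrt t}{2R}\sum_{m\in J_R(v,t)}V_m(u_m(t)),\\
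\Delta_R(v,t)&=\min_{\alpha\in[0,2\pi]}\frac{\sqrt t}{2R}\sum_{m\in J_R(v,t)}
\big|u_m(t)-t^{-1/2}A(v)\cos(\Phi_m+\alpha)\big|^2 .
\end{align*}
The normalization is such that $\int_\R E_R(v,t)\,dv=\cE(u)$.

Call $\theta_0\in(0,\pi)$ \emph{regular} if, for the initial data, $F_0^\pm$ and $M_0^\pm$ have finite nontangential
limits at $\theta_0$, and those of $M_0^\pm$ are nonreal. Almost every point is regular.

\begin{theorem}\label{thm:loc}
Let $\theta_0$ be regular, $v=-\cos\theta_0$, and $R\ge1$. Then
\begin{equation}\label{lower}
\liminf_{t\to\infty}E_R(v,t)\ge\tfrac12A(v)^2 .
\end{equation}
If $E_R(v,t)\to\frac12A(v)^2$ along a sequence $t\to\infty$, then $\Delta_R(v,t)\to0$ along this sequence.
\end{theorem}

\begin{proof}
It is enough to consider a sequence $t\to\infty$ along which $E_R(v,t)$ is bounded, and we may pass to subsequences
freely. With $J=J_R(v,t)$ we then have
\begin{equation}\label{small}
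\sum_{m\in J}u_m(t)^2\le Ct^{-1/2},\qquad\sum_{m\in J}|u_m(t)|\le C .
\end{equation}
Put $S=\sin\theta_0$ and $\omega_m=m\theta_0+2tS$, and introduce variables $\zeta\in\C$ and $y\in(-R,R)$ by
\[
\theta=\theta_0+\zeta t^{-1/2},\qquad n=\floor{vt+y\sqrt t}.
\]
Locally uniformly in $\zeta$,
\begin{equation}\label{phase}
n\theta+t\sin\theta=\tfrac12\omega_{2n}+\varphi+o(1),\qquad\varphi:=y\zeta-\tfrac12S\zeta^2,\qquad
\frac1s=\frac1{2\I S}+O(t^{-1/2}).
\end{equation}
We study the rescaled transfer matrix
\[
Y_t(y,\zeta)=\E^{-\I\omega_{2n}\sigma_3/2}\,\cT_n(t,\theta),
\]
which inherits \eqref{sym}. In this proof, quantities with index $n$ are taken at time $t$ and those with index $0$ at
time $0$. Normalize $\xi_0^\pm=1$. Then for $\im\zeta>0$
\begin{equation}\label{Yt}
Y_t\begin{pmatrix}1&f_0^-\\f_0^+&1\end{pmatrix}
=\begin{pmatrix}1&\E^{-\I\omega_{2n}}f_n^-\\\E^{\I\omega_{2n}}f_n^+&1\end{pmatrix}
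\begin{pmatrix}\E^{-\I\omega_{2n}/2}\xi_n^+&0\\0&\E^{\I\omega_{2n}/2}\xi_n^-\end{pmatrix}.
\end{equation}
The second factor on the left tends, locally uniformly in $\C_+=\{\im\zeta>0\}$, to a constant invertible matrix
$\Gamma_0$. In Steps i)--iii) the value of $y$ is fixed.
\smallskip\\
{\it Step i) Bounds on the imaginary axis.}
By \eqref{fbound} we have $|f_k^\pm|\le1+o(1)$, uniformly in $k$ and for bounded $\zeta\in\C_+$. Let $\zeta=\I\eta$ with
$\eta\ge1$. For large $t$, \eqref{step} and \eqref{small} imply that inside the window
\[
|f_k^+-z^2f_{k+1}^+|+|f_{k+1}^--z^2f_k^-|\le C(|u_{2k+1}|+|u_{2k+2}|),
\]
with $C$ independent of $\eta$. Here $|z|^2=\exp(-2\eta t^{-1/2})$. Iterating from $n$ to the ends of the window and using
the Cauchy--Schwarz inequality, we find
\begin{equation}\label{fdecay}
\limsup_{t\to\infty}|f_n^\pm|\le\E^{-2\eta(R-|y|)}+C\eta^{-1/2},\qquad\zeta=\I\eta .
\end{equation}
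Fix $\eta_0$ for which the right-hand side is less than $1/2$. The product $\xi_n^+\xi_n^-=(1-f_0^+f_0^-)/(1-f_n^+f_n^-)$ is
then bounded at $\zeta=\I\eta_0$. By \eqref{rep}, $\re\big((F_n^++F_n^-)/s\big)$ is bounded above there. In view of
\eqref{phase} and \eqref{Fb}, this real part equals $(2S)^{-1}\im(F_n^++F_n^-)+O(1)$. Both imaginary parts are
nonnegative. Using also the last inequality in \eqref{Fb}, we obtain
\begin{equation}\label{Fone}
0\le\im F_n^\pm\le C,\qquad|F_n^\pm|\le Ct^{1/4}\qquad\text{at }\zeta=\I\eta_0 .
\end{equation}
{\it Step ii) Compactness.}
Let $r^\pm$ be the value of $\re F_n^\pm$ at $\I\eta_0$. The functions $F_n^\pm-r^\pm$ of $\zeta$ have nonnegative imaginary
part and are bounded at one point. So a subsequence converges locally uniformly in $\C_+$. The real numbers $r^\pm$ and
$L_n^\pm(t)$ are $o(t^{1/2})$ by \eqref{Fone} and Lemma~\ref{lem:L}. For bounded $\zeta$ their contribution to the exponent
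in \eqref{rep} is therefore an imaginary constant plus $o(1)$. Finally, $F_0^\pm$ tends to a constant. After passing to a
subsequence, the right-hand side of \eqref{Yt} thus converges locally uniformly in $\C_+$ to
\begin{equation}\label{Ylim}
\Gamma\,\diag(h^+\E^{\I\varphi},h^-\E^{-\I\varphi}),\qquad\Gamma=\begin{pmatrix}1&g^-\\g^+&1\end{pmatrix},
\end{equation}
where $g^\pm$ and $h^\pm$ are holomorphic and
\begin{equation}\label{gh}
|h^\pm|\ge c>0,\qquad|g^\pm|\le1,\qquad g^\pm(\I\eta)\to0\quad\text{as }\eta\to\infty .
\end{equation}

To cross the real axis, let $|\zeta|\le K$ and $\im\zeta>0$. Then $|\im\lambda|$ is comparable to $t^{-1/2}\im\zeta$.
So the transforms $F$, $F_0^\pm$, $F_n^\pm$ are all $O(t^{1/2}/\im\zeta)$. Comparing the Poisson kernels at $\zeta$ and at
$\I\eta_0$ gives $\im F_n^\pm+\im F_0^\pm\le C_K/\im\zeta$. Now \eqref{rep}, \eqref{glue}, and \eqref{phase} show that
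$|\xi_n^\pm|$ and $|1-f_0^+f_0^-|^{-1}$ are at most $\exp(C_K/\im\zeta)$. By \eqref{Yt} and \eqref{sym},
\[
\|Y_t(y,\zeta)\|\le\exp(C_K/|\im\zeta|),\qquad|\zeta|\le K .
\]
Lemma~\ref{lem:lev} shows that $Y_t$ is locally bounded in $\C$. Hence it converges to an entire function $Y$ with
\[
\det Y=1,\qquad Y(\bar\zeta)=\sigma_1\overline{Y(\zeta)}\sigma_1,
\]
and $Y\Gamma_0$ is given by \eqref{Ylim} in $\C_+$.
\smallskip\\
{\it Step iii) The Liouville argument.}
We claim that for some $\beta=\beta(y)\in\C$
\begin{equation}\label{zeta-eq}
\Pi:=(\partial_\zeta Y)Y^{-1}=\begin{pmatrix}\I(y-S\zeta)&\beta\\\bar\beta&-\I(y-S\zeta)\end{pmatrix}.
\end{equation}
The function $\Pi$ is entire, and in $\C_+$ it equals
\begin{equation}\label{Pi}
\Gamma'\Gamma^{-1}+\Gamma\diag\big((\log h^+)',(\log h^-)'\big)\Gamma^{-1}+\I(y-S\zeta)\,\Gamma\sigma_3\Gamma^{-1}.
\end{equation}
By \eqref{gh} and the Schwarz--Pick lemma, $|1-g^+g^-|\ge c\im\zeta/(1+|\zeta|^2)$. Since
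$h^+h^-(1-g^+g^-)=\det\Gamma_0$, we also have
\begin{equation}\label{hb}
c\le|h^\pm|\le C\,|1-g^+g^-|^{-1}.
\end{equation}
Cauchy's estimates and the symmetry of $Y$ give $\|\Pi\|\le C(1+|\zeta|^2)^k|\im\zeta|^{-k}$ for some $k$.
Applying Lemma~\ref{lem:lev} to $(1+r^2)^{-k}\Pi/C$ on discs of large radius $r$, we see that $\Pi$ grows polynomially.
So it is a polynomial.

Let $\zeta=\I\eta$, $\eta\to\infty$. Then $\Gamma$ tends to the identity and $\Gamma'=O(\eta^{-1})$. The harmonic functions
$\log(|h^\pm|/c)$ are nonnegative in $\C_+$ and bounded at these points by \eqref{hb}. By Harnack's inequality,
$(\log h^\pm)'=O(\eta^{-1})$. Thus \eqref{Pi} becomes
\[
\Pi=\frac{\I(y-S\zeta)}{1-g^+g^-}\begin{pmatrix}1+g^+g^-&-2g^-\\2g^+&-1-g^+g^-\end{pmatrix}+O(\eta^{-1}).
\]
The polynomial $\Pi-\I(y-S\zeta)\sigma_3$ is therefore $o(\eta)$, hence constant. Its off-diagonal entries now show that
$g^\pm=O(\eta^{-1})$, and so its diagonal entries vanish. The symmetry of $Y$ yields \eqref{zeta-eq}.
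\smallskip\\
{\it Step iv) The amplitude.}
Take $y=0$ and put $\mu=|\beta(0)|^2/(2S)$. We show that $\mu=\nu(\theta_0)$. The columns $X^+$, $X^-$ of $Y\Gamma_0$ solve
$X'=\Pi X$. The matrix $Y(0)$ has determinant one and preserves $|X^1|^2-|X^2|^2$. Hence the last expression in \eqref{T}
keeps its value if $f_0^\pm$ are replaced by the corresponding ratios $g^\pm(0)$ of the components of $X^\pm(0)$.
By \eqref{Ylim} and \eqref{hb}, $X^+$ tends to zero along the ray $\arg\zeta=3\pi/4$, and $X^-$ along the ray
$\arg\zeta=\pi/4$.

If $\beta=0$, this forces $g^\pm=0$, and $\nu(\theta_0)=0$. Let $\beta\ne0$. The two components of a solution satisfy
\[
x''=(|\beta|^2-S^2\zeta^2\mp\I S)\,x,
\]
with the upper sign for the first component. Recall that the parabolic cylinder function $D_p$ is, up to a factor, the only
solution of $D''(\tau)=(\tau^2/4-p-1/2)D(\tau)$ which vanishes at $+\infty$. Thus the first component of $X^+$ and the
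second component of $X^-$ are multiples of
\[
D_{\I\mu}\big(\sqrt{2S}\,\E^{-3\pi\I/4}\zeta\big)\quad\text{and}\quad D_{-\I\mu}\big(\sqrt{2S}\,\E^{-\pi\I/4}\zeta\big).
\]
The system at $\zeta=0$ then gives
\[
g^+(0)=\frac{\sqrt{2S}\,\E^{-3\pi\I/4}}{\beta}\frac{D'_{\I\mu}(0)}{D_{\I\mu}(0)},\qquad
g^-(0)=\frac{\sqrt{2S}\,\E^{-\pi\I/4}}{\bar\beta}\frac{D'_{-\I\mu}(0)}{D_{-\I\mu}(0)}=-\overline{g^+(0)} .
\]
In terms of Euler's gamma function, $D_p'(0)/D_p(0)=-\sqrt2\,\Gamma(\frac{1-p}2)/\Gamma(-\frac p2)$. For $p=\pm\I\mu$ the
squared modulus of this number is $\mu\tanh(\pi\mu/2)$; see \cite[\S12.2 and \S5.4]{DLMF}. Hence
$|g^\pm(0)|^2=\tanh(\pi\mu/2)$, and \eqref{T} gives
\[
\E^{-\pi\nu(\theta_0)}=\frac{1-\tanh(\pi\mu/2)}{1+\tanh(\pi\mu/2)}=\E^{-\pi\mu}.
\]
{\it Step v) The dependence on $y$.}
For $m\in J$ let $y_m=(m/2-vt)t^{-1/2}$. On the interval $[y_m,y_{m+1})$ set
\[
p_t=\sqrt t\,u_m(t),\qquad U_t=\E^{-\I\omega_m}p_t,\qquad d_t=c_mp_t,
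\]
with $c_m$ evaluated at $\theta_0$, and let these step functions vanish elsewhere. By \eqref{small},
\begin{equation}\label{pnorm}
\|p_t\|_{L^2}^2=\tfrac12\sqrt t\sum_{m\in J}u_m^2=2R\,E_R(v,t)+o(1).
\end{equation}
We may assume that $U_t\to U$ and $d_t\to d$ weakly in $L^2$, and that $Y_t(0,\zeta)$ converges. The limits $U$ and $d$ are
supported in $[-R,R]$, and $d$ is real. By \eqref{step}, the passage from $n$ to $n+1$ multiplies $Y_t$ from the left by
\[
1+\frac{\I\zeta}{\sqrt t}\sigma_3+\sum_{m=2n+1}^{2n+2}\left[\frac{\I u_m}{2S}
\begin{pmatrix}c_m&\E^{-\I\omega_m}\\-\E^{\I\omega_m}&-c_m\end{pmatrix}+O(u_m^2+t^{-1})\right].
\]
By \eqref{small} the errors add up to $O(t^{-1/2})$ over the window. For fixed $\zeta$, the functions $Y_t$ are bounded
and their increments are $O((|y-y'|+t^{-1/2})^{1/2})$. So we can pass to the limit in the summed form of the recursion,
using the Arzel\`a--Ascoli theorem. It follows that $Y_t(y,\zeta)$ converges for all $|y|<R$ to the solution of
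\[
\partial_yY=\cV Y,\qquad\cV=\I\zeta\sigma_3+\frac\I S\begin{pmatrix}d&U\\-\overline U&-d\end{pmatrix},
\]
with the given value at $y=0$. By Steps i)--iii), this limit satisfies \eqref{zeta-eq} for every $y$.
Differentiating the equation in $\zeta$ we see that $\Pi$ is absolutely continuous in $y$ and
$\partial_y\Pi=\I\sigma_3+[\cV,\Pi]$. The upper right entry of this identity is
\[
\beta'=2\I(\zeta+d/S)\beta+2(y-S\zeta)U/S .
\]
Comparing powers of $\zeta$ gives $U=\I\beta$. Together with Step iv) we obtain
\begin{equation}\label{U}
U'=\frac{2\I}S(y+d)\,U,\qquad|U|^2=2S\nu(\theta_0)=\tfrac14A(v)^2\qquad\text{on }(-R,R).
\end{equation}
{\it Step vi) Conclusion.}
Let $Z_t=2\re(\E^{\I\omega_m}U)$ on $[y_m,y_{m+1})$, $m\in J$, and $Z_t=0$ elsewhere. Since $0<\theta_0<\pi$, the step
functions $\E^{2\I\omega_m}$ and $c_m\E^{\I\omega_m}$ tend weakly to zero. Hence $\|Z_t\|_{L^2}^2$ and
$\langle p_t,Z_t\rangle$ both tend to $2\|U\|_{L^2}^2=RA(v)^2$. By \eqref{pnorm},
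\[
2R\,E_R(v,t)=RA(v)^2+\|p_t-Z_t\|_{L^2}^2+o(1),
\]
which proves \eqref{lower}. If $E_R(v,t)\to\frac12A(v)^2$, then $p_t-Z_t\to0$ in $L^2$. In this case $d$ is the weak limit
of $c_mZ_t$, which is zero. So $U=\frac12A(v)\E^{\I(y^2/S+\alpha)}$ with a real constant $\alpha$, by \eqref{U}.
Taylor's formula gives $\Phi_m=\omega_m+y_m^2/S+o(1)$ on $J$. Therefore $Z_t-A(v)\cos(\Phi_m+\alpha)\to0$ in $L^2$ over the
window, and $\Delta_R(v,t)\to0$.
\end{proof}

\section{Soliton resolution}
\label{sec:main}

It remains to add up the energy found in the last two sections.

\begin{theorem}\label{thm:main}
Let $u(t)$ be a solution of \eqref{toda} with $u(0)\in\ell^2$. Then
\begin{equation}\label{sumrule}
\cE(u)=\sum_{j\ge1}(\sinh2\kappa_j-2\kappa_j)+4\int_0^\pi\nu(\theta)\sin^2\theta\,d\theta .
\end{equation}
There are functions $x_j(t)$ satisfying \eqref{path} and a slow phase $\alpha$ such that, with $w$ given by \eqref{rad},
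\begin{equation}\label{mainK}
\limsup_{t\to\infty}\Big\|u(t)-\sum_{j=1}^KQ^j(x_j(t))-w(t)\Big\|_{\ell^2}^2\le C\sum_{j>K}\cE_j
\end{equation}
for every finite $K\le N$, where $C$ depends only on $\cE(u)$. In particular, \eqref{main} holds. One can take $N(t)=N$ if
$N$ is finite.
\end{theorem}

\begin{proof}
{\it Step i)} Write $\cE[I]=\sum_{m\in I}V_m(u_m(t))$. Let $I_0(t)$ be any interval of integers with endpoints
$\pm2t+o(t)$, and let $I_j(t)=J_1(v_j,t)$ for $j\ge1$. We claim that
\begin{equation}\label{lowj}
\liminf_{t\to\infty}\cE[I_j(t)]\ge\cE_j,\qquad j\ge0 .
\end{equation}
For $r<1$ and large $t$ we have $\cE[I_0]\ge\int_{-r}^rE_1(v,t)\,dv$. So the case $j=0$ follows from
Theorem~\ref{thm:loc} and Fatou's lemma.

For $j\ge1$ let $u^j(t)$ be the sequence $u(t)\one_{I_j(t)}$ shifted to the left by $2n_j(t)$. Since
$n_j(t)=v_jt+o(t^{1/2})$, the shifted intervals exhaust $\Z$. Every sequence of times tending to infinity has a subsequence
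along which $u^j(t)$ converges pointwise to some $\tilde u\in\ell^2$. By Lemma~\ref{lem:ef} the shifted eigenfunctions are
precompact in $\ell^2$, so $\lambda_j$ is an eigenvalue of the operator belonging to $\tilde u$. Lemma~\ref{lem:sum} gives
$\cE(\tilde u)\ge\cE_j$, and \eqref{lowj} follows from Fatou's lemma.

The velocities $v_j$ are distinct and $|v_j|>1$. Hence any finitely many of the intervals $I_j(t)$, $j\ge0$, are disjoint
for large $t$, and \eqref{lowj} implies $\sum_{j\ge0}\cE_j\le\cE(u)$. The opposite inequality is Lemma~\ref{lem:sum}.
This proves \eqref{sumrule}, for every element of $\ell^2$. It also shows that $A\in L^2$ and that nothing is lost in
\eqref{lowj}:
\begin{equation}\label{exact}
\cE[I_j(t)]\to\cE_j\quad(j\ge0),\qquad
\cE\Big[\Z\setminus\bigcup_{j=0}^KI_j(t)\Big]\to\sum_{j>K}\cE_j .
\end{equation}
{\it Step ii)} Let $j\ge1$. By \eqref{exact}, each pointwise limit $\tilde u$ from Step i) satisfies
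$\cE(\tilde u)=\cE_j=\lim\cE(u^j(t))$. Thus no energy escapes to infinity, and the convergence holds in $\ell^2$.
Applying \eqref{sumrule} to $\tilde u$, we see that $\lambda_j$ is its only eigenvalue outside $[-2,2]$ and that its
function $\nu$ vanishes. By Lemma~\ref{lem:one}, $\tilde u=Q^j(x)$ for some $x$. Hence the distance from $u^j(t)$ to the
family $\{Q^j(x)\}$ tends to zero, and we can choose $x_j(t)$ with
\begin{equation}\label{solconv}
\|u(t)\one_{I_j(t)}-Q^j(x_j(t))\|_{\ell^2}\to0 .
\end{equation}
All limits $\tilde u$ are nonzero, so $x_j(t)-n_j(t)=O(1)$ as $t\to\infty$. Now \eqref{path} follows from
Lemma~\ref{lem:ef}.
\smallskip\\
{\it Step iii)} Fix $R$. By \eqref{exact} with $I_0=\{|m|\le2t+2R\sqrt t\}$,
\[
\limsup_{t\to\infty}\int_{-1}^1E_R(v,t)\,dv\le\cE_0=\frac12\int_{-1}^1A^2dv .
\]
By \eqref{lower} and dominated convergence, the positive part of $\frac12A^2-E_R$ tends to zero in $L^1$. Consequently
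\begin{equation}\label{L1}
E_R(\cdot,t)\to\tfrac12A^2\quad\text{in }L^1(-1,1).
\end{equation}
Every sequence of times thus has a subsequence along which this convergence holds almost everywhere. Along it
$\Delta_R\to0$ almost everywhere, by Theorem~\ref{thm:loc}. Since $\Delta_R\le C(E_R+A^2)$, we conclude that
$\Delta_R(\cdot,t)\to0$ in $L^1(-1,1)$.
\smallskip\\
{\it Step iv)} We now construct the phase. Let $R=R(t)\le t^{1/4}$ tend to infinity so slowly that
$\int_{-1}^1\Delta_R(v,t)\,dv$ still tends to zero, and put $h=2Rt^{-1/2}$. For $\tau\in[0,h)$ the windows $J_R(v,t)$ with
$v\in\tau+h\Z$ form a partition of $\Z$. Let $A_t$ be the step function which equals $A(v)$ on $[v-h/2,v+h/2)$ for these
$v$. The mean value over $\tau$ of
\[
h\sum_{v\in(\tau+h\Z)\cap(-1,1)}\Delta_R(v,t)+\|A_t-A\|_{L^2}^2
\]
is
\[
\int_{-1}^1\Delta_R(v,t)\,dv+\frac1h\int_{-h/2}^{h/2}\|A(\cdot+r)-A\|_{L^2}^2\,dr=o(1).
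\]
Choose $\tau=\tau(t)$ for which this mean is not exceeded, and let $I_0(t)$ be the union of the windows with $|v|<1$.
The minimizing phases in $\Delta_R$ define a step function $\alpha_t:\R\to[0,2\pi]$ such that
\begin{equation}\label{phys}
u_m(t)\one_{I_0(t)}(m)-t^{-1/2}A_t\Big(\frac m{2t}\Big)\cos\Big(\Phi_m+\alpha_t\Big(\frac m{2t}\Big)\Big)\to0
\quad\text{in }\ell^2 .
\end{equation}
Mollify $\alpha_t$ on the scale $(R/t)^{1/2}$. This changes it only on a fraction $O(R^{-1/2})$ of each window, so
\eqref{phys} remains true. The $l$th derivative of $\alpha_t$ is now $O((t/R)^{l/2})$. Hence
$\alpha(\theta,t)=\alpha_t(-\cos\theta)+\pi/4$ is a slow phase.

Given $\delta>0$, take $A^\delta\in C_c^\infty(-1,1)$ with $\|A-A^\delta\|_{L^2}\le\delta$. Replacing $A_t$ by $A^\delta$ in
\eqref{phys} costs at most $C\delta+o(1)$ in $\ell^2$. The resulting wave train is $w[A^\delta,\alpha]+o(1)$ by
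Proposition~\ref{prop:free}, and $w[A^\delta,\alpha]$ is within $\delta$ of $w=w[A,\alpha]$ by \eqref{pars}. Therefore
\[
\|u(t)\one_{I_0(t)}-w(t)\|_{\ell^2}\to0 .
\]
Combining this with \eqref{solconv} and \eqref{exact} we obtain \eqref{mainK}. If $N=\infty$, then \eqref{main} follows by
letting $N(t)$ grow sufficiently slowly.
\end{proof}

\begin{corollary}\label{cor}
Every finite-energy solution satisfies \eqref{decay} and \eqref{distr}. If suitable translates of $u(t_k)$ converge in
$\ell^2$ for some sequence $t_k\to\infty$, then $u$ is zero or a single soliton.
\end{corollary}

\begin{proof}
By \eqref{pars}, Proposition~\ref{prop:free}, and interpolation, $\|w(t)\|_{\ell^p}\to0$ for $p>2$. This gives
\eqref{decay}. The measure $E_1(v,t)\,dv$ arises from $\sum_mV_m(u_m(t))\delta_{m/2t}$ by averaging over intervals of length
$2t^{-1/2}$. So \eqref{distr} follows from \eqref{exact} and \eqref{L1}. Under the last hypothesis, the limit measure in
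\eqref{distr} is concentrated at one point. Then $\nu=0$ almost everywhere and $N\le1$. If $N=0$, then $u=0$ by
\eqref{sumrule}. If $N=1$, Lemma~\ref{lem:one} applies.
\end{proof}

\begin{remark}\label{rem:back}
The sequence $u_{-m}(-t)$ also solves \eqref{toda}, and reflection changes neither the eigenvalues nor \eqref{nu}. Hence
\eqref{main} holds as $t\to-\infty$ too, with the same $\lambda_j$ and the same $\nu$. The scattering is thus elastic
throughout the energy space: each soliton and each Fourier mode of the radiation leaves with the energy it came with.
\end{remark}

\begin{remark}\label{rem:lp}
Even \eqref{decay} with $p=\infty$ fails for some data in $\bigcap_{p>2}\ell^p$. Let $\tilde u(t)$ be the solution with
$\tilde u_m(0)=-\delta_{m,1}$. Its operator has norm at most $2$, so $N=0$. By Remark~\ref{rem:back} there are
$t_k\to\infty$ with $\|\tilde u(-t_k)\|_{\ell^{2+1/k}}\le2^{-k}$. For any integers $n_k$ the sequence
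\[
u_m(0)=\sum_{k\ge1}\tilde u_{m-2n_k}(-t_k)
\]
belongs to every $\ell^p$, $p>2$, and is bounded by one. Bounded data have unique global solutions
\cite[Sect.~12.2]{tjac}. By compactness and uniqueness, the flow at a fixed time is continuous on bounded sets with respect
to pointwise convergence. If $n_k$ increases fast enough, we therefore have $u_{2n_k+1}(t_k)<-1/2$ for all $k$. But the odd
entries of every soliton are positive.
\end{remark}

\begin{remark}\label{rem:path}
Let $u_m(0)=(1+|m|)^{\gamma-1}$ with $1/3<\gamma<1/2$. Then $u(0)\in\ell^2$, and $H$ has eigenvalues above $2$ by the
variational principle. The function $L^-$ is bounded, while $|L^+(x)|$ grows like $|x|^\gamma$. By \eqref{path}, the
corresponding solitons deviate from the line $v_jt$ by an amount of exact order $t^\gamma$.
\end{remark}

\end{document}
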